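\documentclass[12pt]{article}
\usepackage{a4,amsthm,amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\hs}[1]{\|#1\|_{\rm HS}}
\def\dif{{\rm d}}

\begin{document}
\title{Recognizing forcing pairs of graphs is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of graphs is $p$-forcing if every sequence of large graphs in which its members have asymptotically the same densities as in the random graph $G(n,p)$ is quasirandom. In 1989, Chung, Graham and Wilson raised the problem of characterizing forcing families. We show that no algorithmic characterization exists: for every $p\in(0,1)$, it is undecidable whether a given pair of connected bipartite graphs is $p$-forcing.
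\end{abstract}

\section{Introduction}
\label{sec:intro}

The theory of quasirandom graphs goes back to R\"odl~\cite{rodl}, Thomason~\cite{thomason} and Chung, Graham and Wilson~\cite{cgw}. One of its basic results says that two densities suffice to certify randomness. If the densities of $K_2$ and $C_4$ in a sequence of large graphs tend to $p$ and $p^4$, then the density of every graph $H$ tends to $p^{e(H)}$. In the language of graph limits, constant graphons are finitely forcible~\cite{ls}.

A family of graphs is called {\em $p$-forcing\/} if it can replace $\{K_2,C_4\}$ in this statement. Many such families are known. They include every pair of distinct even cycles~\cite{cgw} and the pairs $\{K_2,K_{a,b}\}$ with $a,b\ge2$~\cite{st}. Every graph with an edge belongs to a forcing pair~\cite{hps}, and further examples involving non-bipartite graphs can be found in~\cite{chps,hkpp,liliu1,rs}. The forcing conjecture~\cite{cfs,st} proposed a description of the forcing pairs that contain $K_2$. The general problem was raised, for $p=1/2$, already by Chung, Graham and Wilson~\cite{cgw}.

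\begin{problem}
\label{prob}
Characterize the forcing families of graphs.
\end{problem}

\noindent We show that Problem~\ref{prob} has no algorithmic solution, for $p=1/2$ or for any other density. A single graph never forms a $p$-forcing family, so the following theorem concerns the smallest families for which the problem is non-trivial.

\begin{theorem}
\label{thm:main}
For every $p\in(0,1)$, no algorithm decides whether a given pair of connected bipartite graphs is $p$-forcing. In fact, the set of $p$-forcing pairs of such graphs is not recursively enumerable.
\end{theorem}

Several other questions about densities are known to be undecidable. Hatami and Norin~\cite{hn} proved this for the validity of linear inequalities between densities, and Blekherman, Raymond and Wei~\cite{brw} for inequalities in weighted graphs. Li and Liu~\cite{liliu2} proved it for the uniqueness of the extremal limit in hypergraph Tur\'an problems. Very recently, comparing two homomorphism counts was shown to be undecidable~\cite{bag1,bag2}. Problem~\ref{prob} leaves less room for an encoding than these questions do. There are no coefficients and no right hand sides to choose, the density $p$ is fixed, and the answer depends on the case of equality. Moreover, it does not help to list all graphs that occur in a complicated constraint, since the list is forcing as soon as it contains, say, two distinct even cycles.

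Our source of undecidability is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen~\cite{mip}. Its connection to trace inequalities for matrices is known, see~\cite{ks,msz}; we need a homogeneous version, which we prove directly. We also expand densities around a constant graphon in terms of signed kernels, as Lov\'asz~\cite{local} did in his work on the local Sidorenko conjecture. The main new step is the construction of two graphs whose expansions first differ in a prescribed trace polynomial, while all remaining terms are controlled on the whole range of graphons that is relevant for the given density.

We now describe the proof informally. A Turing machine is encoded by a noncommutative polynomial of degree four, which takes a negative trace on some symmetric matrices if and only if the machine halts. Each monomial is represented by a connected graph of maximum degree three, called a necklace. We subdivide the edges of the necklaces by shorter and longer paths in all possible ways, and distribute the resulting graphs between two graphs $F$ and $G$ according to the signs in the inclusion--exclusion formula. Because the degrees are at most three, all terms cancel to the leading order except for the densities of the necklaces themselves. Finally, we attach many long cycles to $G$ and a path with the same number of edges to $F$. The cycles outweigh all errors, but they are too long to affect the leading term. If the machine does not halt, then $G$ has larger density than $F$ in every relevant non-constant graphon. If it halts, then the difference of the densities changes sign arbitrarily close to the constant graphon.

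\section{Definitions}
\label{sec:def}

This section fixes our notation and states the external result that we use. We refer to~\cite{book} for background on graph limits. All graphs are finite and simple, $e(H)$ is the number of edges of $H$, and $[k]=\{1,\ldots,k\}$.

A {\em kernel\/} is a bounded symmetric measurable function $W:[0,1]^2\to\RR$, and a {\em graphon\/} is a kernel with values in $[0,1]$. It is a {\em step kernel\/} if $[0,1]$ can be split into finitely many intervals, called {\em steps}, such that $W$ is constant on the product of any two of them. The {\em density\/} of a graph $H$ in $W$ is
\[t(H,W)=\int_{[0,1]^{V(H)}}\prod_{uv\in E(H)}W(x_u,x_v)\,\dif x .\]
If $H$ has a distinguished vertex, its {\em root}, then $t_x(H,W)$ is the same integral with the variable of the root fixed to $x$. When rooted graphs are glued at their roots, these functions multiply.

A kernel $W$ defines a self-adjoint Hilbert--Schmidt operator $T_W$ on the real space $L^2[0,1]$. We call $W$ {\em positive semidefinite\/} if $T_W$ is. If $W\ge0$ and $T_W\ne0$, then the operator norm $\|T_W\|$ is an eigenvalue of $T_W$ with a non-negative eigenfunction. We write $W^j(x,y)$ for the density of the path with $j$ edges whose ends are fixed to $x$ and $y$. Thus $W^j$ is the kernel of $T_W^j$, and $W^j(x,x)=t_x(C_j,W)$ for $j\ge3$. The kernel $\varphi(x)\varphi(y)$ is denoted by $\varphi\otimes\varphi$.

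\subsection{Forcing families}

Let $p\in(0,1)$. A family of graphs is {\em $p$-forcing\/} if every graphon $W$ that satisfies $t(H,W)=p^{e(H)}$ for all members $H$ of the family equals $p$ almost everywhere. By the compactness of the space of graphons, this agrees with the definition in terms of graph sequences.

\subsection{Nonlocal games}

A {\em game\/} consists of two disjoint finite sets $\QQ_1$ and $\QQ_2$ of questions, a finite set of answers, and rational weights $\omega(x,y,a,b)\ge0$, where $x\in\QQ_1$, $y\in\QQ_2$, and $a$ and $b$ are answers. The weight is the probability of the pair of questions $(x,y)$ if the answers $(a,b)$ win, and it is zero otherwise. Put $\QQ=\QQ_1\cup\QQ_2$.

A {\em strategy\/} consists of a unit vector $\psi\in\mathbb{C}^d\otimes\mathbb{C}^d$, where $d$ is any positive integer, and positive semidefinite $d\times d$ matrices $E_{q,a}$ such that $\sum_aE_{q,a}=I$ for every $q\in\QQ$. Its {\em value\/} is
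\[\sum_{x,y,a,b}\omega(x,y,a,b)\,\langle\psi,(E_{x,a}\otimes E_{y,b})\psi\rangle .\]
The {\em entangled value\/} of the game is the supremum of the values of all strategies. Halting always refers to the empty input.

\begin{theorem}[Ji, Natarajan, Vidick, Wright and Yuen~\cite{mip}]
\label{thm:mip}
There is an algorithm that assigns to every Turing machine $\MM$ a game whose entangled value is $1$ if $\MM$ halts, and is at most $1/2$ otherwise.
\end{theorem}

\section{Necklaces}
\label{sec:necklace}

In this section, we encode a Turing machine by a linear combination of connected graphs of maximum degree three that all have the same number of edges. We first encode it by a polynomial.

\begin{lemma}
\label{lem:trace}
From a Turing machine $\MM$, one can compute an integer $k$ and a non-zero polynomial
\[\Phi(X_1,\ldots,X_k)=\sum_{w\in[k]^4}\gamma_w\,X_{w_1}X_{w_2}X_{w_3}X_{w_4}\]
with integer coefficients in noncommuting variables such that the following holds. If $\MM$ does not halt, then $\Tr\Phi(Y_1,\ldots,Y_k)\ge0$ for all real symmetric matrices $Y_1,\ldots,Y_k$ of equal size. If $\MM$ halts, then $\Tr\Phi(Y_1,\ldots,Y_k)<0$ for some real symmetric matrices $Y_1,\ldots,Y_k$, each with trace zero.
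\end{lemma}

\begin{proof}
Take the game from Theorem~\ref{thm:mip} and one variable $X_{q,a}$ for each question $q$ and answer $a$. Put $R_{q,a}=X_{q,a}^2$ and $\rho_q=\sum_aR_{q,a}$, and fix $q_0\in\QQ$. Let $\Phi$ be a positive multiple, with integer coefficients, of
\begin{equation}
\label{eq:poly}
3\rho_{q_0}^2+6|\QQ|\sum_{q\in\QQ}(\rho_q-\rho_{q_0})^2-4\sum_{x,y,a,b}\omega(x,y,a,b)R_{x,a}R_{y,b} .
\end{equation}
It is homogeneous of degree four, and the coefficient of $X_{q_0,a}^4$ is positive. We will use the identity
\begin{equation}
\label{eq:state}
\langle\psi,(E\otimes E')\psi\rangle=\Tr\left(\rho E\rho E'^{\,\mathsf T}\right)\quad\mbox{for }\psi=\sum_{i,j}\rho_{ij}\,e_i\otimes e_j ,
\end{equation}
which holds for every real symmetric matrix $\rho$.

Suppose that $\MM$ does not halt, and substitute real symmetric matrices for the variables. Let $\rho=\rho_{q_0}+\sum_q|\rho_q-\rho_{q_0}|$, where $|Y|=(Y^2)^{1/2}$. Then $0\preceq R_{q,a}\preceq\rho_q\preceq\rho$. Hence all the matrices vanish on the null space of $\rho$, and we can assume that $\rho$ is invertible. The matrices $E_{q,a}=\rho^{-1/2}R_{q,a}\rho^{-1/2}$ are positive semidefinite, and $\sum_aE_{q,a}\preceq I$. For each $q$, add $I-\sum_aE_{q,a}$ to one of them; this does not decrease any of the numbers $\Tr(\rho E_{x,a}\rho E_{y,b})$. Together with the vector $\psi/\hs{\rho}$, we obtain a strategy, and~\eqref{eq:state} gives
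\[\sum_{x,y,a,b}\omega(x,y,a,b)\Tr(R_{x,a}R_{y,b})\le\tfrac12\hs{\rho}^2 .\]
On the other hand,
\[\hs{\rho}^2\le\Big(\hs{\rho_{q_0}}+\sum_q\hs{\rho_q-\rho_{q_0}}\Big)^2\le\tfrac32\hs{\rho_{q_0}}^2+3|\QQ|\sum_q\hs{\rho_q-\rho_{q_0}}^2 .\]
So the trace of~\eqref{eq:poly} is non-negative.

Suppose that $\MM$ halts, and take a strategy with value $v>3/4$. By the Schmidt decomposition, we can assume that its vector is as in~\eqref{eq:state}, with $\rho$ non-negative and diagonal and $\Tr\rho^2=1$. Let $X_{q,a}$ be the positive square root of $\rho^{1/2}E_{q,a}\rho^{1/2}$ if $q\in\QQ_1$, and of $\rho^{1/2}E_{q,a}^{\mathsf T}\rho^{1/2}$ if $q\in\QQ_2$. Then $\rho_q=\rho$ for every $q$, and the trace of~\eqref{eq:poly} is $3-4v<0$. These matrices are Hermitian. Viewing them as real symmetric matrices of twice the size doubles the trace of $\Phi$. Replacing each resulting matrix $Y$ with $Y\oplus(-Y)$ doubles it again, since the degree of $\Phi$ is even, and makes each matrix traceless.
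\end{proof}

For $j\in[k]$, let $J_j$ be the rooted graph formed by a path with $k+1-j$ edges that starts at the root, and a cycle of length $j+2$ attached to the other end of the path. For $w\in[k]^4$, the {\em necklace\/} $H_w$ is obtained from a cycle with vertices $v_1,v_2,v_3,v_4$ by identifying each $v_i$ with the root of a new copy of $J_{w_i}$. Every necklace is connected, has maximum degree three, and has $m=4k+16$ edges. For a kernel $K$, we define
\[Q(K)=\sum_{w\in[k]^4}\gamma_w\,t(H_w,K) .\]

\subsection{The sign of $Q$}

We need to be able to prescribe third moments of eigenfunctions.

\begin{lemma}
\label{lem:moments}
For every real symmetric tensor $(C_{\alpha\beta\gamma})$ over a finite index set, there are orthonormal step functions $\psi_\alpha$ on $[0,1]$ with $\int\psi_\alpha=0$ and $\int\psi_\alpha\psi_\beta\psi_\gamma=C_{\alpha\beta\gamma}$.
\end{lemma}

\begin{proof}
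By polarization, $C=\sum_iv_i\otimes v_i\otimes v_i$ for finitely many vectors $v_i$. Choose $\sigma>0$ so small that $\Sigma=I-\sigma\sum_iv_iv_i^{\mathsf T}$ is positive semidefinite. A random variable with mean zero that takes as values the two roots of $x^2-x/\sigma-\sigma$ has second moment $\sigma$ and third moment $1$. Let $\xi_i$ be independent copies of it, and let $\xi$ be an independent uniform vector of signs. The random vector $\sum_i\xi_iv_i+\Sigma^{1/2}\xi$ has finitely many values, mean zero, covariance $I$ and third moments $C$. Its coordinates can be realized as step functions on $[0,1]$.
\end{proof}

\begin{proposition}
\label{prop:Q}
If $\MM$ does not halt, then $Q(K)\ge0$ for every positive semidefinite kernel $K$. If $\MM$ halts, then there is a positive semidefinite step kernel $K_0$ with $T_{K_0}1=0$ and $Q(K_0)<0$.
\end{proposition}

\begin{proof}
Let $K$ be positive semidefinite. Let $D_j$ be the operator of multiplication by the bounded function $h_j(x)=t_x(J_j,K)$, and put $X_j=T_K^{1/2}D_jT_K^{1/2}$. These are self-adjoint Hilbert--Schmidt operators, and
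\[t(H_w,K)=\Tr(D_{w_1}T_KD_{w_2}T_KD_{w_3}T_KD_{w_4}T_K)=\Tr(X_{w_1}X_{w_2}X_{w_3}X_{w_4}) .\]
Hence $Q(K)=\Tr\Phi(X_1,\ldots,X_k)$. Each $X_j$ is the limit, in the Hilbert--Schmidt norm, of its compressions to the first $d$ vectors of an orthonormal basis. So the first claim follows from Lemma~\ref{lem:trace}.

Suppose that $\MM$ halts, and let $Y_1,\ldots,Y_k$ be the traceless $d\times d$ matrices from Lemma~\ref{lem:trace}. We use the indices $u_1,\ldots,u_d$, $y_1,\ldots,y_k$ and $z_1,\ldots,z_k$, and we put $\mu_{u_a}=\mu_{y_l}=1$ and $\mu_{z_i}=i$. The matrix $(i^{j+2})_{j,i\in[k]}$ is invertible. Let $Z$ be its inverse, so that $\sum_ii^{j+2}Z_{il}$ is $1$ if $j=l$, and $0$ otherwise. For $s>0$, define a symmetric tensor by
\[C_{y_lu_au_b}=s\,(Y_l)_{ab}\qquad\mbox{and}\qquad C_{y_lz_iz_i}=Z_{il} ;\]
all entries not obtained from these by permuting the indices are zero. Take the functions $\psi_\alpha$ from Lemma~\ref{lem:moments}, and set $K_0=\sum_\alpha\mu_\alpha\,\psi_\alpha\otimes\psi_\alpha$. This is a positive semidefinite step kernel with $T_{K_0}1=0$.

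Since $K_0^{j+2}(y,y)=\sum_\alpha\mu_\alpha^{j+2}\psi_\alpha(y)^2$, we have
\[h_j=\sum_\beta\mu_\beta^{k+1-j}\Big(\sum_\alpha\mu_\alpha^{j+2}C_{\alpha\alpha\beta}\Big)\psi_\beta .\]
The inner sum vanishes unless $\beta=y_l$ for some $l$, in which case it equals $s\Tr Y_l+\sum_ii^{j+2}Z_{il}$. Therefore $h_j=\psi_{y_j}$. The operator $X_j$ vanishes on the orthogonal complement of the functions $\psi_\alpha$, and on their span it has the entries $\sqrt{\mu_\alpha\mu_\beta}\,C_{y_j\alpha\beta}$. Thus it is the direct sum of $sY_j$ and a diagonal matrix that does not depend on $s$. It follows that $Q(K_0)$ is the sum of $s^4\Tr\Phi(Y_1,\ldots,Y_k)$ and a constant, which is negative for large $s$.
\end{proof}

\section{The two graphs}
\label{sec:graphs}

Theorem~\ref{thm:main} is a consequence of the following more precise statement.

\begin{theorem}
\label{thm:pair}
There is an algorithm that, given a Turing machine $\MM$ and a rational number $p_0\in(0,1)$, outputs connected bipartite graphs $F$ and $G$ with $e(F)=e(G)$ and with the following properties.
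\begin{itemize}
\item If $\MM$ does not halt, then $\{F,G\}$ is $p$-forcing for every $p\in[p_0,1)$.
\item If $\MM$ halts, then for every $p\in(0,1)$ there are non-constant step graphons $W$, arbitrarily close to $p$ in the uniform norm, such that $t(F,W)=t(G,W)=p^{e(F)}$.
\end{itemize}
\end{theorem}

Indeed, given $p$, fix a rational $p_0\in(0,p]$. Then $\{F,G\}$ is $p$-forcing if and only if $\MM$ does not halt, and the set of machines that do not halt is not recursively enumerable.

Here we define $F$ and $G$; they are analyzed in Section~\ref{sec:proof}. We use three even lengths,
\begin{equation}
\label{eq:lengths}
L=2m+4,\qquad \ell=Lm+2=(L-2)(m+1),\qquad L'=\ell+4 .
\end{equation}

\begin{description}
\item{\em The branches.} Fix a vertex $r$ in each necklace $H_w$. For $S\subseteq E(H_w)$, replace each edge in $S$ with a path of length $L$ and each other edge with a path of length $L'$. Then join $r$ to a new vertex, the root, by a path of length $L'$. The resulting rooted graph is the {\em branch\/} $H_{w,S}$.

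\item{\em The cores.} For every $w$ and $S$, take $|\gamma_w|$ copies of $H_{w,S}$. Assign them to $G_0$ if $(-1)^{|S|}\gamma_w>0$, and to $F_0$ otherwise. The rooted graphs $F_0$ and $G_0$ are obtained by gluing the branches assigned to them at their roots.

\item{\em The attachments.} The graph $G$ is obtained from $G_0$ by attaching $N$ cycles of length $\ell$ to the root. The graph $F$ is obtained from $F_0$ by attaching to the root one end of a path of length $N\ell$. The integer $N$ is chosen in Section~\ref{sec:proof}.
\end{description}

The graphs $F$ and $G$ are connected. They are bipartite because $L$, $L'$ and $\ell$ are even. The alternating sum over all $S\subseteq E(H_w)$ of any affine function of $|S|$ is zero. Hence $F_0$ and $G_0$ consist of the same number $n\ge1$ of branches, and $e(F_0)=e(G_0)$. In particular, $e(F)=e(G)$.

\section{Proof of Theorem~\ref{thm:pair}}
\label{sec:proof}

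Put $B=p_0^{-2}$. We call a kernel $W$ {\em normalized\/} if $0\le W\le B$ and $\|T_W\|=1$. In Subsections~\ref{sec:norm}--\ref{sec:far}, we compare the densities of $F$ and $G$ in a normalized kernel $W$, with no assumption on $\MM$.

The constants implicit in the notation $O(\cdot)$ in these subsections depend only on $\Phi$ and $B$. In particular, they depend on neither $W$ nor $N$. Each of them results from bounding an explicit finite sum of products term by term, so an upper bound on it can be computed from $\Phi$ and $B$. Consequently, the small rational number $\eta\in(0,1)$ and the large integer $N$ chosen below can be computed, too.

\subsection{Normalized kernels}
\label{sec:norm}

Let $\varphi\ge0$ satisfy $\|\varphi\|_2=1$ and $\varphi(x)=\int W(x,y)\varphi(y)\,\dif y$ for every $x$. Then $\varphi\le B$. Define
\[U=W-\varphi\otimes\varphi,\qquad\lambda=\|T_U\|,\qquad\delta=\|\varphi-1\|_2,\qquad\Delta=\delta^2+\lambda^\ell .\]
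Note that $\lambda\le1$, and that $\Delta=0$ only if $W=1$ almost everywhere. Since $\int(\varphi-1)=-\delta^2/2$, we have for every fixed integer $j\ge0$ that
\begin{equation}
\label{eq:phi}
\|\varphi^j-1\|_1=O(\delta)\qquad\mbox{and}\qquad\int\varphi^j=1+O(\delta^2) .
\end{equation}

The function $U(x,\cdot)$ is the projection of $W(x,\cdot)$ orthogonal to $\varphi$, so its $L^2$-norm is at most $B$. For $j\ge2$ we have $U^j(x,y)=\langle U(x,\cdot),T_U^{j-2}U(y,\cdot)\rangle$, and therefore
\begin{equation}
\label{eq:power}
W^j=\varphi\otimes\varphi+U^j\qquad\mbox{and}\qquad|U^j(x,y)|\le B^2\lambda^{j-2} .
\end{equation}

Let $K=U^L$ and $\kappa=\lambda^{L-2}$. The kernel $K$ is positive semidefinite, $T_K\varphi=0$, and $|K|\le B^2\kappa$. By~\eqref{eq:lengths}, $\kappa^{m+1}=\lambda^\ell$, which gives
\begin{equation}
\label{eq:errors}
\kappa^{2m}\le\kappa^{m+1}\le\Delta\qquad\mbox{and}\qquad\delta\kappa^m\le\delta^2+\kappa^{2m}\le\Delta .
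\end{equation}

Finally, let $c(x)=W^\ell(x,x)=\varphi(x)^2+u(x)$, where $u(x)=U^\ell(x,x)$. As $\ell$ is even,
\begin{equation}
\label{eq:u}
0\le u\le B^2\lambda^{\ell-2}\qquad\mbox{and}\qquad\int u=\Tr T_U^\ell\ge\lambda^\ell .
\end{equation}
Since $\|T_W\|=1$, we also have
\begin{equation}
\label{eq:c}
0\le c(x)\le\int W(x,y)^2\,\dif y\le B\int W(x,y)\,\dif y\le B^2 .
\end{equation}
With $f_0(x)=t_x(F_0,W)$ and $g_0(x)=t_x(G_0,W)$, the two densities are
\begin{equation}
\label{eq:dens}
t(F,W)=\langle f_0,T_W^{N\ell}1\rangle\qquad\mbox{and}\qquad t(G,W)=\int g_0\,c^N .
\end{equation}

\subsection{Inclusion and exclusion}
\label{sec:incl}

This subsection is the only place where we use that necklaces are connected and have maximum degree three. For $S\subseteq E(H_w)$, let
\[\tau_w(S)=\int\varphi(x_r)\prod_{vv'\in S}W^L(x_v,x_{v'})\prod_{vv'\in E(H_w)\setminus S}\varphi(x_v)\varphi(x_{v'})\,\dif x .\]
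Applying~\eqref{eq:power} to the paths of length $L'$ in the branch, we get
\begin{equation}
\label{eq:branch}
t_x(H_{w,S},W)=\tau_w(S)\,\varphi(x)+O(\lambda^{\ell+2}) .
\end{equation}

\begin{lemma}
\label{lem:incl}
If $\eta$ is small enough and $\delta,\lambda\le\eta$, then all the numbers $\tau_w(S)$ belong to $[1/2,2]$, and
\[\sum_{S\subseteq E(H_w)}(-1)^{|S|}\log\tau_w(S)=t(H_w,K)+O(\Delta)\qquad\mbox{for every }w\in[k]^4 .\]
\end{lemma}

\begin{proof}
Let $E=E(H_w)$, and let $a_S$ be the integral defining $\tau_w(S)$ with $W^L$ replaced by $K$. Then $a_S=O(\kappa^{|S|})$, and~\eqref{eq:phi} yields
\[a_\emptyset=1+O(\delta)\qquad\mbox{and}\qquad a_E=t(H_w,K)+O(\delta\kappa^m) .\]

Say that $S$ {\em has a leaf\/} if some vertex $v$ is incident with exactly one edge $vv'$ of $S$. The variable $x_v$ then enters the integral $a_S$ only through a factor $K(x_{v'},x_v)\varphi(x_v)^j$ with $j\ge0$. Since $T_K\varphi=0$,
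\[\int K(x_{v'},y)\varphi(y)^j\,\dif y=\int K(x_{v'},y)\left(\varphi(y)^j-\varphi(y)\right)\dif y=O(\delta\kappa) .\]
Hence $a_S=O(\delta\kappa^{|S|})$ whenever $S$ has a leaf.

Consider the multilinear polynomial $P(s)=\sum_{S\subseteq E}a_S\prod_{i\in S}s_i$ on $[0,1]^E$. Since $W^L=\varphi\otimes\varphi+K$, its value at the indicator vector of $S$ is $\tau_w(S)$. We have $P=1+O(\delta+\kappa)$ on the whole cube, so $1/2\le P\le2$ if $\eta$ is small enough. Write $\partial_S$ for the mixed derivative that differentiates once in each variable $s_i$, $i\in S$. Then $\partial_SP=a_S+O(\kappa^{|S|+1})$ on the cube.

As $m$ is even, the alternating sum in the lemma equals the integral of $\partial_E\log P$ over the cube. By the chain rule,
\[\partial_E\log P=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\;P^{-|\pi|}\prod_{S\in\pi}\partial_SP ,\]
where $\pi$ ranges over the partitions of $E$ into non-empty blocks. The partition with one block contributes $a_E/P=t(H_w,K)+O(\delta\kappa^m+\kappa^{m+1})$.

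Let $\pi$ have at least two blocks. Since $H_w$ is connected, some vertex is incident with edges from two different blocks. Its degree is at most three, so one of these blocks contains exactly one edge at this vertex and thus has a leaf. The contribution of $\pi$ is therefore $O(\delta\kappa^m+\kappa^{m+1})$. The lemma now follows from~\eqref{eq:errors}.
\end{proof}

\subsection{Kernels close to the constant}
\label{sec:near}

Assume that $\delta,\lambda\le\eta$. Let $\alpha$ be the product of the numbers $\tau_w(S)$ over the $n$ branches of $F_0$, and let $\beta$ be the corresponding product for $G_0$. Then $\alpha,\beta\in[2^{-n},2^n]$, and~\eqref{eq:branch} gives
\begin{equation}
\label{eq:cores}
f_0=\alpha\varphi^n+O(\lambda^{\ell+2})\qquad\mbox{and}\qquad g_0=\beta\varphi^n+O(\lambda^{\ell+2}) .
\end{equation}
By Lemma~\ref{lem:incl} and the way in which the branches were assigned, $\log(\beta/\alpha)=Q(K)+O(\Delta)$. Since $Q(K)^2=O(\kappa^{2m})=O(\Delta)$, it follows that
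\[\beta-\alpha=\alpha\,Q(K)+O(\Delta) .\]

The function $T_W^{N\ell}1$ differs from $\langle\varphi,1\rangle\varphi$ by a function of $L^2$-norm at most $\lambda^{N\ell}\le\lambda^\ell$. So~\eqref{eq:phi}, \eqref{eq:dens} and~\eqref{eq:cores} imply that $t(F,W)=\alpha+O(\Delta)$ and $\int g_0=\beta+O(\Delta)$. Thus
\begin{equation}
\label{eq:lead}
\int g_0-t(F,W)=\alpha\,Q(K)+O(\Delta) .
\end{equation}

We next estimate the effect of one attached cycle. Since $\int\varphi^2=1$,
\[\int\varphi^n(c-1)=\int(\varphi^n-1)(\varphi^2-1)+\int u+\int(\varphi^n-1)u .\]
The first integral on the right is at least $\delta^2$, because $(z^n-1)(z^2-1)\ge(z-1)^2$ for $z\ge0$. By~\eqref{eq:phi} and~\eqref{eq:u}, the second is at least $\lambda^\ell$ and the third is $O(\delta\lambda^{\ell-2})$. Moreover, $\delta\lambda^{\ell-2}\le\lambda^{\ell/2-2}\Delta\le\lambda\Delta$. Using~\eqref{eq:c} and~\eqref{eq:cores}, we obtain
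\[\int g_0(c-1)\ge\beta\Delta-O(\lambda\Delta)\ge2^{-n-1}\Delta ,\]
provided that $\eta$ is small enough. This is the last requirement on $\eta$, which is fixed from now on.

We have $g_0\ge0$, and $c^N\ge1+N(c-1)$ by Bernoulli's inequality. Together with~\eqref{eq:dens} and~\eqref{eq:lead}, this shows that
\[t(G,W)-t(F,W)\ge\alpha\,Q(K)+2^{-n-1}N\Delta-O(\Delta) .\]
Hence, if $N$ is large enough, every normalized kernel with $\delta,\lambda\le\eta$ satisfies
\begin{equation}
\label{eq:near}
t(G,W)-t(F,W)\ge\alpha\,Q(K)+\Delta .
\end{equation}

\subsection{Kernels far from the constant}
\label{sec:far}

Assume that $\delta>\eta$ or $\lambda>\eta$, and put $\theta=\eta^\ell/2$. We first check that the positive part of $c-1$ satisfies $\int(c-1)_+\ge\theta$. If $\lambda>\eta$, this holds because $\int(c-1)=\int u\ge\lambda^\ell$. If $\delta>\eta$, it holds because
\[\int(c-1)_+\ge\int(\varphi^2-1)_+=\frac12\int|\varphi^2-1|\ge\frac{\delta^2}{2} .\]

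Let $A=\{x:c(x)\ge1+\theta/2\}$. By~\eqref{eq:c}, the measure of $A$ is at least $\theta/(2B^2)$, and $\int W(x,y)\,\dif y\ge1/B$ for every $x\in A$. So the function $V(x,y)=1_A(x)W(x,y)/B$, which has values in $[0,1]$, has integral at least $\theta/(2B^4)$. Let $v$ be the number of vertices of $G_0$. The graph $G_0$ is a subgraph of $K_{v,v}$ with its root in the first class. Two applications of Jensen's inequality give
\[\int_Ag_0\ge\int\prod_{i,j\in[v]}V(x_i,y_j)\,\dif x\,\dif y\ge\left(\frac{\theta}{2B^4}\right)^{v^2} .\]
By~\eqref{eq:dens},
\[t(G,W)\ge\left(1+\frac\theta2\right)^N\left(\frac{\theta}{2B^4}\right)^{v^2}\qquad\mbox{and}\qquad t(F,W)\le\|f_0\|_2\le B^{e(F_0)} .\]
Hence, if $N$ is large enough, every normalized kernel with $\delta>\eta$ or $\lambda>\eta$ satisfies
\begin{equation}
\label{eq:far}
t(G,W)>t(F,W) .
\end{equation}

We fix $N$ such that~\eqref{eq:near} and~\eqref{eq:far} hold and $N\ell\ge e(F_0)$. This completes the description of the algorithm.

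\subsection{Machines that do not halt}

Suppose that $\MM$ does not halt. Let $p\in[p_0,1)$, let $W$ be a graphon with $t(F,W)=t(G,W)=p^{e(F)}$, and put $\sigma=\|T_W\|$. Since $F$ contains a path with $N\ell$ edges and $e(F)\le2N\ell$,
\[p^{2N\ell}\le t(F,W)\le\langle1,T_W^{N\ell}1\rangle\le\sigma^{N\ell} .\]
Thus $\sigma\ge p_0^2$, and the kernel $W/\sigma$ is normalized. The graphs $F$ and $G$ have the same density in $W/\sigma$ because $e(F)=e(G)$. By~\eqref{eq:far}, this kernel has $\delta,\lambda\le\eta$. Its kernel $K$ is positive semidefinite, so $Q(K)\ge0$ by Proposition~\ref{prop:Q}, and~\eqref{eq:near} implies that $\Delta=0$. Hence $W$ is constant almost everywhere, and the constant must be $p$. We conclude that $\{F,G\}$ is $p$-forcing.

\subsection{Machines that halt}

Suppose that $\MM$ halts, and let $K_0$ be the kernel from Proposition~\ref{prop:Q}. Taking the $L$-th roots of its eigenvalues, we obtain a non-zero step kernel $U_0$ with $U_0^L=K_0$ and $T_{U_0}1=0$. In this subsection, the implicit constants may also depend on $N$ and $U_0$.

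For small $\varepsilon>0$, the kernel $W_0=1+\varepsilon U_0$ is normalized, and it has $\varphi=1$, $\delta=0$, $\lambda=O(\varepsilon)$ and $K=\varepsilon^LK_0$. It also has $c=1+O(\varepsilon^\ell)$, and so $t(G,W_0)=\int g_0+O(\varepsilon^\ell)$. Every necklace has $m$ edges, so~\eqref{eq:lead} gives
\[t(G,W_0)-t(F,W_0)=\alpha\,\varepsilon^{Lm}Q(K_0)+O(\varepsilon^{Lm+2}) .\]
As $\alpha\ge2^{-n}$ and $Q(K_0)<0$, the difference is negative for all small $\varepsilon$.

Next, take a non-constant positive step function $\varphi_1$ with $\|\varphi_1\|_2=1$ and $|\varphi_1-1|\le\varepsilon$, and let $W_1=\varphi_1\otimes\varphi_1$. For small $\varepsilon$, this kernel is normalized, and it has $\lambda=0$, $K=0$ and $0<\delta\le\eta$. So $t(G,W_1)>t(F,W_1)$ by~\eqref{eq:near}.

By the intermediate value theorem, there is $s\in(0,1)$ such that $F$ and $G$ have the same density in the step kernel $W_s=(1-s)W_0+sW_1$. This kernel is not constant, because the function $T_{W_s}1=1-s+s\langle\varphi_1,1\rangle\varphi_1$ is not. Moreover, $W_s=1+O(\varepsilon)$ uniformly. Given $p\in(0,1)$, put
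\[W=\frac{p}{t(F,W_s)^{1/e(F)}}\;W_s .\]
Then $t(F,W)=t(G,W)=p^{e(F)}$ and $W=p+O(\varepsilon)$ uniformly. In particular, $W$ is a graphon when $\varepsilon$ is small. This finishes the proof of Theorem~\ref{thm:pair}.\qed

\section{Conclusion}
\label{sec:concl}

Our results limit both ways of settling whether a particular pair is forcing. First, since the $p$-forcing pairs are not recursively enumerable, no sound method with algorithmically checkable proofs certifies all of them. This applies in particular to sum-of-squares arguments. Second, counterexamples can be very complicated. By Tarski's theorem, it is decidable whether the equations $t(F,W)=2^{-e(F)}$ and $t(G,W)=2^{-e(G)}$ have a non-constant solution with at most a given number of steps. Theorem~\ref{thm:pair} therefore shows that, among the pairs that have a non-constant step solution, the least number of steps is not bounded by any computable function of the pair.

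Two variants of Problem~\ref{prob} are not covered by our argument. The number of cycles attached to $G$ depends on $p_0$, so we obtain no result on deciding whether a pair is $p$-forcing for all $p\in(0,1)$ simultaneously. Also, the cancellation in Lemma~\ref{lem:incl} needs branches in both graphs, so the construction does not apply to pairs in which one of the graphs is $K_2$.

\end{document}
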